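# Poisson last-passage percolation in high dimension: the fluctuation exponent is $O(1/d)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give independent exponential weights to the points of a Poisson process in $\mathbb R\times\mathbb R^d$. Let $L_T$ be the maximum, over directed paths from $(0,0)$ to $(T,0)$, of the collected weight minus the kinetic energy. This is a weighted, $d$-dimensional version of a model of Berger and Torri. We prove that for large $d$ the fluctuations of $L_T$ around its linear growth are at most of order $T^{C/d}$, where $C$ is a universal constant. The optimal path wanders by at most $T^{1/2+C/d}$. The order $1/d$ is the one predicted for the Kardar–Parisi–Zhang exponents in high dimension. The fluctuation bound extends to last-passage percolation under a global entropy constraint.

## 1. Introduction

We first review what is known and predicted about the fluctuations of last-passage percolation (LPP), and then define the model. The results are stated in Section 2, and Section 3 collects the tools. Section 4 proves the estimate through which the dimension enters. Section 5 derives the theorems from it by an induction on scales.

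### 1.1. Hammersley's problem and its exponents in higher dimension

Write $T^\chi$ for the fluctuations of the passage time over a duration $T$, and $T^\xi$ for the transversal displacement of the optimal path. Throughout, $d$ is the number of transversal dimensions.

In Hammersley's planar problem, $d=1$, exact formulas give $\chi=1/3$ and $\xi=2/3$ [2, 15]. Berger and Torri [8] replaced Hammersley's Lipschitz condition by Hölder or entropy conditions and found the order of growth. They asked about the fluctuations and the transversal exponent of these models. For some other non-solvable planar models, preliminary preprints from December 2026 announce the full scaling limit; see the account in [18].

For $d\ge2$ no exact solution is known, and the dependence of $\chi$ on $d$ is an old question. Wolf and Kertész [21] proposed $\chi=1/(2d+1)$, and Kim and Kosterlitz [17] proposed $\chi=1/(d+2)$. Renormalization arguments [9] and simulations [20] also point to the order $1/d$.

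Rigorous upper bounds have stayed close to $1/2$. Kesten [16] proved $\chi\le1/2$ in first-passage percolation. Benjamini, Kalai and Schramm [6] gained a logarithm, as did Graham [12] for LPP. Basu, Sidoravicius and Sly [5] obtained $\chi\le1/2-\varepsilon$ for isotropic planar models. Armstrong and Bou-Rabee [1] recently proved the same bound for isotropic models in every dimension, for some $\varepsilon>0$. We obtain $\chi\le C/d$.

### 1.2. Definition of the model

Let $\omega$ be a Poisson process on $\mathbb R\times\mathbb R^d\times(0,\infty)$ with intensity $dt\,dx\,e^{-w}dw$. Its law is $\mathbb P$. For an $H^1$ path $\gamma:[0,T]\to\mathbb R^d$, let $\Omega(\gamma)$ be the sum of the weights $w$ of the points $(t,\gamma(t),w)\in\omega$, and put
$$\mathrm{Ent}(\gamma)=\frac12\int_0^T|\dot\gamma(t)|^2dt .$$
We study
$$L_T=\sup_{\gamma(0)=\gamma(T)=0}\{\Omega(\gamma)-\mathrm{Ent}(\gamma)\},\qquad 
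\mathcal L_B(T)=\sup_{\substack{\gamma(0)=\gamma(T)=0\\ \mathrm{Ent}(\gamma)\le BT}}\Omega(\gamma).$$
With $d=1$ and unit weights, these are the Poissonian polymer and the entropy-constrained LPP of [8, Sections 4.1 and 2.3], with parameters $a=2$, $b=1$. The first is also the variational problem of Bakhtin, Cator and Khanin [3]. Weighted versions appear in [4].

## 2. Directed LPP in high dimension

### 2.1. Entropy as a cost

**Theorem 2.1.** *There are universal constants $C_0,d_0$ with the following property. Let $d\ge d_0$ and $\kappa=C_0/d$. There are $\mu\in(0,\infty)$ and $C_d<\infty$ such that, for all $T\ge1$,*
$$\mathbb E\exp\Big(\frac{|L_T-\mu T|}{C_dT^{\kappa}}\Big)\le2,\qquad \mathbb E\max_{t\le T}|\gamma_T(t)|^2\le C_dT^{1+\kappa},$$
*where $\gamma_T$ is the a.s. unique maximizer. In particular $\chi\le C_0/d$ and $\xi\le \frac12+\frac{C_0}{2d}$, with both exponents understood as upper limits.*

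### 2.2. Entropy as a global constraint

Put $q=d/(d+2)$ and $\mathtt c(B)=\min_{b>0}(\mu b^{-q}+bB)$.

**Theorem 2.2.** *Let $d\ge d_0$ and $B>0$. There are $c,C>0$, depending on $d$ and $B$, such that for $T\ge1$*
$$\mathbb P\big(|\mathcal L_B(T)-\mathtt c(B)T|>T^{3\kappa}\big)\le Ce^{-cT^\kappa}.$$

**Remark 2.3.** We prove the upper half of the prediction $\chi\asymp1/d$, and no lower bound. The constants $C_0,d_0$ are large, so nothing follows in low dimension. The exponential law of the weights is essential in Lemma 3.3, and the unit weights of [8] are not covered.

### 2.3. Strategy

Suppose that $L_T$ is unusually large. The *excess* of a time interval measures how unlikely it is that $L_T$ stays large when that interval is resampled. The argument has three parts.

1. Two separated intervals cannot carry independent excesses of total size below $\eta d$ (Proposition 4.1). Each would locate the optimal path near itself, and the two locations would be correlated in all $d$ coordinates.
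2. An excess of order $d$ can therefore be followed to shorter and shorter intervals, losing $O(1)$ at each scale. It survives for $cd$ scales (Lemma 5.2).
3. A constant change of the exponential tilt compensates for this loss (Proposition 5.4). So the fluctuations grow by at most a constant factor when $T$ is multiplied by $e^{cd}$.

The picture was suggested by polymers on hierarchical lattices [11]. Shear arguments are standard in this setting [3, 19]. The nested norms of Section 5.2 are of the kind used in replica symmetry breaking [13]. Inductions on scales also appear in [1, 5], but there they rest on improvements of the Efron–Stein inequality, which we do not use.

## 3. Preliminary tools

Fix $T\ge2$, and write $L=L_T$ and $\gamma=\gamma_T$. For a set of times $U$, let $\omega_U$ be the restriction of $\omega$ to $U$. Let $\mathbb E_U$ denote integration over $\omega_U$ alone, and let $\mathcal G_U=\sigma(\omega_{U^c})$. For an interval $W$, we write $RW$ for the concentric interval of length $R|W|$. Constants $C$ are universal unless a subscript indicates otherwise.

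### 3.1. First moments

Identify a finite set $\Delta$ of points with its linear interpolation from $(0,0)$ to $(t,0)$. The Mecke formula and Gaussian integration give, for $b>0$,
$$\mathbb E\sum_{\Delta\subset\omega_{(0,t)}}e^{\Omega(\Delta)/2-b\,\mathrm{Ent}(\Delta)}\le\exp\big(2t(2\pi t/b)^{d/2}\big).\tag{3.1}$$
Hence the supremum defining $L$ is attained. The maximizer is a.s. unique because the weights have a density.

Uniqueness implies *coalescence*. If two environments agree up to time $s$ and their maximizers share a point at time $s$, then the maximizers agree up to time $s$. The same holds with time reversed.

Let $L^*=\sup\{\Omega-\frac12\mathrm{Ent}\}$, over the same paths as $L$. Then
$$0\le L\le L^*,\qquad \max|\gamma|^2\le4TL^*,\qquad \log\mathbb Ee^{L^*/2}\le C_dT^{1+d/2}.\tag{3.2}$$
Call an interval $I$ *$H$-tame* if $\mathbb E_Ie^{L^*/2}\le e^H$. This is an event in $\mathcal G_I$.

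### 3.2. Three inequalities

Let $h$ be an $\mathbb R^d$-valued step function with integral zero, vanishing outside an interval $U\subset[0,T]$. Write $\|h\|$ for its $L^2$ norm. The shear $\tau_h(t,x,w)=(t,x+\int_0^th,w)$ preserves $\mathbb P$ and acts only on $\omega_U$.

**Lemma 3.1 (shear).** *We have $L\circ\tau_h\ge L-\int h\cdot d\gamma-\frac12\|h\|^2$. Consequently, for $0<\lambda\le\frac12$,*
$$\mathbb E_Ue^{\lambda(L+\int h\cdot d\gamma)}\le e^{\lambda\|h\|^2/2}\,\mathbb E_Ue^{\lambda L}.$$

*Proof.* Use the sheared maximizer as a competitor. Then apply the resulting inequality to $-h$ and integrate. ∎

Set $S(y)=(1+e^{-2y})^{-1}$. Then
$$S(y)\le\min(1,e^y,e^{2y}),\qquad 0<(\log S)'<2,\qquad (\log S)''\ge-1.$$

**Lemma 3.2 (disjoint maximizers).** *Let $X_1,X_2$ be increasing affine functions of two passage values, regarded as functions of $\omega_V$ for an interval $V$. The two fixed environments outside $V$ may differ, and either problem may be sheared. Then*
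$$\mathbb E_V\big[S(X_1)S(X_2);\ \text{the maximizers use no common point of }\omega_V\big]\le\mathbb E_VS(X_1)\;\mathbb E_VS(X_2).$$

*Proof.* The BK inequality for marked Poisson processes [7] bounds the probability that two increasing events occur disjointly by the product of their probabilities. It extends to unbounded regions by monotone convergence. On the event above, any two increasing events $\{X_1>y_1\}$ and $\{X_2>y_2\}$ that hold are witnessed by disjoint finite sets of points. Apply BK and integrate against $S'(y_1)S'(y_2)\,dy_1dy_2$. ∎

For an interval $I$ and $|\lambda|\le\frac12$, define
$$\phi_I(\lambda)=\log\mathbb E_Ie^{\lambda(L-\mathbb E_IL)}\ge0 .$$

**Lemma 3.3 (convexity).** *Almost surely, $\phi_I(a\lambda)\le a^2\phi_I(\lambda)$ and $\phi_I(-\lambda)\le\phi_I(\lambda)$, for all $0\le a\le1$ and $0\le\lambda\le\frac12$.*

*Proof.* It suffices to show that $\phi_I(\lambda)/\lambda$, which vanishes at $0$, is convex. We use Chen's theorem [10, Theorem 1]: if $Z$ is a standard Gaussian vector and $F$ is convex with all exponential moments finite, then $\lambda^{-1}\log\mathbb Ee^{\lambda F(Z)}$ is convex on $\mathbb R$.

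Fix $\omega_{I^c}$ and restrict $\omega_I$ to a bounded box. Cut the box into cells of volume $v$, and choose one site per cell, with distinct times. Replace the points in the box by independent weights $(E-\log(1/v))_+$ at these sites, where $E$ is standard exponential.

By log-concavity of the Gaussian tail, $E$ is a convex function of a standard Gaussian variable. The passage value is a supremum of sums of weights plus constants, so it is also a convex function of Gaussian variables. Chen's theorem applies after the weights are approximated from below by Lipschitz convex functions.

As $v\to0$, the nonzero weights converge in law to the Poisson process in the box. The passage value is continuous at configurations with distinct times in the interior of $I$, since $L^*<\infty$ leaves only finitely many usable outside points. It lies between zero and a constant plus the total weight in the box. That weight has bounded exponential moments of order $3/4$, so convexity passes to the limit. Finally, let the box increase to $I\times\mathbb R^d$. ∎

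### 3.3. The excess of a set of times

For $0<\lambda\le\frac14$, introduce a level $z\in\mathbb R$ and put $X=\lambda(L-z)$. Define the probability measure
$$\mathbb Q_\lambda(d\omega,dz)=\frac{2\lambda}{\pi\,\mathbb Ee^{\lambda L}}\,e^{\lambda z}S(X)\,\mathbb P(d\omega)\,dz .$$
We write $\mathbb Q=\mathbb Q_\lambda$ when $\lambda$ is clear, and $\mathbb Q[\cdot]$ for expectation. Under $\mathbb Q$, the environment has law proportional to $e^{\lambda L}\mathbb P$, and $X$ is independent of it, with density $1/(\pi\cosh y)$.

Define
$$S_U=\mathbb E_US(X),\qquad u(U)=-\log S_U\ge0 .$$
We call $u(U)$ the *excess* of $U$. It is a function of $z$ and $\omega_{U^c}$. Given these, $\omega_U$ has density $S(X)/S_U$ with respect to its Poisson law.

**Lemma 3.4.** *For finite unions of intervals $U,V$, and an interval $I$:*

- (a) $\mathbb Q[e^{u(U)-u(V)}\mid z,\mathcal G_V]=1$ *if* $U\subset V$;
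- (b) $\mathbb Q[e^{u(U\cup V)-u(U)-u(V)}\mid z,\mathcal G_{U\cup V}]\le1$;
- (c) $\mathbb Q(\mathbb E_Ie^X>e^y\mid\mathcal G_I)\le e^{-y}$;
- (d) $\mathbb Q[e^{u(I)/4}\mid\mathcal G_I]\le2e^{\phi_I(2\lambda)/2}$;
- (e) $\mathbb Q[e^{-u(I)/2}\mid\mathcal G_I]\le2e^{-\phi_I(\lambda)/4}$.

*Proof.* (a) The expectation equals $\mathbb E_V[S(X)/S_U]=1$.

(b) Bound $S(X)$ by $1$. Given $z$ and $\mathcal G_{U\cup V}$, the variables $S_U$ and $S_V$ are independent under $\mathbb P$, each with mean $S_{U\cup V}$.

(c) Given $\mathcal G_I$, the level $z$ has density $\frac2\pi\lambda e^{\lambda z}S_I/\mathbb E_Ie^{\lambda L}$. So $\log\mathbb E_Ie^X$ has density at most $e^{-y}$.

(d) Insert $S_I^{3/4}\le\min(1,\mathbb E_Ie^{2X})^{3/4}$ in the same density and integrate over $z$. The result is at most $2(\mathbb E_Ie^{2\lambda L})^{1/2}/\mathbb E_Ie^{\lambda L}\le2e^{\phi_I(2\lambda)/2}$.

(e) We have $u(I)\ge\lambda L-\log\mathbb E_Ie^{\lambda L}-X$ and $\mathbb Q[e^{X/2}]=\sqrt2$. So the expectation is at most $\sqrt2\exp(\phi_I(\lambda/2)-\phi_I(\lambda)/2)$. Now use Lemma 3.3. ∎

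Thus the excess is monotone and subadditive, up to errors with exponential tails.

## 4. Two separated intervals cannot both carry an excess

Identify an interval $I\subset[0,T]$ with $[0,16]$ by an affine change of time, and put
$$\alpha=u[2,16]-u[7,16],\qquad\beta=u[0,14]-u[0,9].$$

**Proposition 4.1.** *For every $\varepsilon>0$ there are $C_\varepsilon$ and $\eta\in(0,1)$ such that the following holds for all large $d$, uniformly in $T,I,\lambda$. On the event $\{S_I\ge e^{-\eta d},\ \mathbb E_Ie^X\le e^{\eta d}\}$,*
$$\mathbb Q(\alpha\ge C_\varepsilon,\ \beta\ge C_\varepsilon\mid z,\mathcal G_I)\le\varepsilon .$$

*Proof.* Fix $z$ and $\omega_{I^c}$. Let $P$ be the Poisson law of $\omega_I$, let $Q=S(X)P/S_I$, and put $\nu=\eta d$. Then
$$Q\le e^\nu P,\qquad Q\le e^{\nu+X}P.$$
Rescale space so that the kinetic term in $X$ is $\frac12\int|\dot\gamma|^2$. Lemma 3.1 then holds with $X$ in place of $L$ and with $\lambda=1$.

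We use parameters $M\ge2$, $\delta\in(0,1)$, $N\in\mathbb N$ and $A\ge1$. They are chosen in this order at the end, before $\eta$. For quantities indexed by a coordinate, write $\langle f_i\rangle=d^{-1}\sum_{i=1}^dQ[f_i]$.

The proof constructs two random vectors $F$ and $\zeta$. Step 3 shows that they are almost orthogonal. Step 4 shows that they are positively correlated if $\alpha$ and $\beta$ are often both large.

*Step 1: Gaussian bounds and definitions.* Lemma 3.1 gives
$$Q[e^{\int h\cdot d\gamma}]\le e^{2\nu+\|h\|^2/2}.\tag{4.1}$$
For a scalar step function $h$ on $I$ with integral zero, put $\gamma[h]=\int h\,d\gamma\in\mathbb R^d$. Multiplying $h$ by a Gaussian vector and averaging (4.1) gives $Q[\exp(|\gamma[h]|^2/4\|h\|^2)]\le e^{3d}$. Hence
$$Q[|\gamma[h]|^2]\le12d\|h\|^2,\qquad Q(|\gamma[h]|>4\sqrt d\,\|h\|)\le e^{-d}.\tag{4.2}$$

Put $J_0=[2,7]$. Cut $[9,14]$ into $N$ equal intervals $J_j=[s_{j-1},s_j]$, and set $\beta_j=u[0,s_j]-u[0,s_{j-1}]$, so that $\sum_j\beta_j=\beta$. Define
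$$v=\gamma(2)-\gamma(1),\qquad Y(s)=\gamma(s)-\gamma(2)-(s-2)v,\qquad Y^j=Y(s_{j-1}).$$
Let $O_i$ be the largest oscillation of the coordinate $Y_i$ over one of $J_1,\dots,J_N$.

To bound $O_i$, cut $[9,14]$ into $k$ equal intervals. Each increment of $Y$ is some $\gamma[h]$ with $\|h\|^2\le30/k$. Let $\Delta_{k,i}$ be the largest absolute increment of $Y_i$. Summing (4.1) over a choice of interval and sign in each coordinate gives
$$Q\big[e^{\sqrt k\sum_i\Delta_{k,i}}\big]\le(2k)^de^{17d}.$$
Thus $\langle\Delta_{k,i}\rangle\le(17+\log2k)/\sqrt k$. Chaining over $k=N,2N,4N,\dots$ yields
$$\langle O_i\rangle\le CN^{-1/3},\qquad\Big\langle\sup_{[9,14]}|Y_i|\Big\rangle\le C.\tag{4.3}$$
The second bound uses the first with $N=1$, together with (4.2) for $Y(9)$.

Let $\psi(y)=\min(1,(y/A-1)_+)$, and put
$$c_j=\psi(\alpha)\,\psi(\beta_j)\prod_{k<j}(1-\psi(\beta_k)),\qquad c=\sum_{j=1}^Nc_j\in[0,1].$$
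If $c_j>0$, then $\alpha,\beta_j\ge A$. If $\alpha,\beta\ge2AN$, then $c=1$. It therefore suffices to make $Q[c]$ small.

Write $[\cdot]_M$ for coordinatewise truncation to $[-M,M]$. Let $g$ vanish outside $[7,15]$, equal $1$ on $[8,14]$, and be linear in between. Set
$$F=\sum_jc_j[Y^j]_M,\qquad\zeta=\gamma[g'].$$

*Step 2: an excess determines the path.* Given $\omega_{[0,7]}$, sample two independent continuations under $Q$. Let $\varpi$ be the conditional probability that their maximizers share no point of $\omega_{J_0}$. Lemma 3.2 gives $\mathbb E_{J_0}[S_{[7,16]}^2\varpi]\le S_{[2,16]}^2$, and therefore
$$Q[e^\alpha\varpi]\le1 .$$

Put $p_j=\gamma(2)+(s_{j-1}-2)v$. By coalescence, the two samples give the same $p_j$ with conditional probability at least $1-\varpi$. Let $\hat p_j$ be the atom of mass greater than $1/2$ of the conditional law of $p_j$, or $0$ if there is none. It is a function of $\omega_{[0,7]}$, and $p_j\ne\hat p_j$ has conditional probability at most $2\varpi$. Hence
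$$Q(\alpha\ge A,\ p_j\ne\hat p_j)\le2e^{-A}.$$

Apply the same argument backwards in time, with $J_j$ in place of $J_0$, to
$$q_j=\gamma(s_j)-\tfrac5N\big(\gamma(15)-\gamma(14)\big).$$
We obtain a function $\hat q_j$ of $\omega_{[s_{j-1},16]}$ such that $Q(\beta_j\ge A,\ q_j\ne\hat q_j)\le2e^{-A}$.

The vector $Y^j-(q_j-p_j)$ is some $\gamma[h]$ with $\|h\|^2\le30/N$. Put $r=22/\sqrt N$ and
$$G_j=\{|Y^j-(\hat q_j-\hat p_j)|\le r\sqrt d\}.$$
By (4.2),
$$Q(c_j>0,\ G_j^c)\le4e^{-A}+e^{-d}.\tag{4.4}$$

*Step 3: $F$ and $\zeta$ are almost orthogonal.* Fix $j$ and write $\mathbb E'=\mathbb E_{[0,s_{j-1}]}$. Call a value of $\omega_{[s_{j-1},16]}$ *good* if
$$\mathbb E'[S(X);G_j]\ge e^{-2\nu}\quad\text{and}\quad\mathbb E'e^X\le e^{3\nu}.$$
The $Q$-probability that $G_j$ holds and this value is not good is at most $2e^{-\nu}$.

We have $Y^j=\gamma[h]$ with $h$ supported in $[1,s_{j-1}]$ and $\|h\|^2\le156$. So, for a good value and a unit vector $\mathbf n$, Lemma 3.1 gives
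$$\mathbb E'\big[S(X);\,Y^j\cdot\mathbf n>r\sqrt d\big]\le e^{3\nu-r^2d/312}.\tag{4.5}$$

We claim that the vectors $\hat q_j$ coming from good values all lie within $4r\sqrt d$ of a deterministic list of at most $2e^{2\nu}$ points.

Otherwise there are $k=\lfloor2e^{2\nu}\rfloor+1$ good values whose vectors $q^1,\dots,q^k$ are pairwise more than $4r\sqrt d$ apart. The sets
$$\Sigma_a=\Big\{p:\ (q^a-p)\cdot\frac{q^a-q^b}{|q^a-q^b|}\le2r\sqrt d\ \text{ for all }b\ne a\Big\}$$
are then disjoint. Evaluate $\mathbb E'$ at the $a$-th good value. The law of $\hat p_j$ under $P$ does not depend on this value. Using $S\le1$, the definition of $G_j$ and (4.5), we get
$$P(\hat p_j\in\Sigma_a)\ge e^{-2\nu}-ke^{3\nu-r^2d/312}\ge\tfrac12e^{-2\nu},$$
provided $\eta$ is small in terms of $r$ and $d$ is large. These probabilities sum to more than $1$, which proves the claim.

For each listed point $q^a$, the vector $y=[q^a-\hat p_j]_M$ is a function of $\omega_{[0,7]}$, and $|y|\le M\sqrt d$. Since $g'$ is supported in $[7,15]$ and $\|g'\|^2=2$, Lemma 3.1 gives
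$$Q(|y\cdot\zeta|>rd)\le2e^{2\nu-r^2d/(4M^2)}.$$
For small $\eta$ and large $d$, the sum of these bounds over the list is at most $e^{-\nu}$.

On $G_j$, for a good value, $[Y^j]_M$ is within $5r\sqrt d$ of one of these vectors $y$. Also $|\zeta|\le6\sqrt d$ except with probability $e^{-d}$. Together with (4.4), this shows that $|F\cdot\zeta|\le31rd$ outside an event of probability $CN(e^{-A}+e^{-\nu})$. By Cauchy–Schwarz and (4.2),
$$\frac1dQ[|F\cdot\zeta|]\le CN^{-1/2}+CM\sqrt{N(e^{-A}+e^{-\nu})}.\tag{4.6}$$

*Step 4: $F$ and $\zeta$ are correlated.* For a coordinate $i$, let $\tau$ be the shear that displaces points by $\delta g(t)e_i$. Put
$$D^\pm=\frac{S(X\circ\tau^{\pm1})}{S(X)},\qquad a=(\log S)'(X)\in(0,2).$$
Then $Q[f\circ\tau]=Q[fD^-]$ for bounded $f$. By Lemma 3.1, $X\circ\tau^{\pm1}\ge X\mp\delta\zeta_i-\delta^2$, and so
$$D^-\ge1+\delta a\zeta_i-3\delta^2(1+\zeta_i^2).$$
This inequality holds for every $\delta\in(-1,1)$, and $Q[D^-]=1$. Hence $Q[a\zeta_i]=0$, and the nonnegative difference between its two sides has mean $3\delta^2Q[1+\zeta_i^2]$. Therefore
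$$\langle|D^--1-\delta a\zeta_i|\rangle\le C\delta^2,\qquad\langle(D^--2)_+\rangle\le C\delta^2.\tag{4.7}$$
In particular,
$$\langle F_i\circ\tau-F_i\rangle\le\frac{2\delta}dQ[|F\cdot\zeta|]+CM\delta^2.\tag{4.8}$$

We now bound the left side of (4.8) from below, starting with the cutoffs $c_j$. For $U\subset I$, possibly empty, the shear commutes with $\mathbb E_U$. Hence
$$D_U:=\frac{S_U\circ\tau}{S_U}=Q[D^+\mid\mathcal G_U].$$
We have $Q[D_U]=1$ and $\log D^+\ge-2(1+|\zeta_i|)$, so Jensen's inequality gives
$$\langle|\log D_U|\rangle\le C.\tag{4.9}$$
Since $\psi$ is $1/A$-Lipschitz, it follows that
$$\Big\langle\sum_j|c_j\circ\tau-c_j|\Big\rangle\le C_N/A.\tag{4.10}$$

Next we show that the maximizer moves with the shear. Let $(V,b)$ be $(J_0,\alpha)$ or $(J_j,\beta_j)$. Let $\mathcal D_V$ be the event that the maximizers for $\omega$ and $\tau\omega$ use no common point of $\omega_V$. Then
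$$Q\Big[e^b\frac{S_V}{S(X)}\Big]=1,\qquad Q\Big[\frac{S(X)}{S_V}\,\frac{D^+}{D_V};\ \mathcal D_V\Big]\le1 .$$
The identity follows by integrating over $\omega_V$, and the inequality is Lemma 3.2.

By Markov's inequality, $S(X)/S_V\ge e^{b-A/4}$ except with probability $e^{-A/4}$. By (4.9), $D^+/D_V\ge e^{-A/4}$ except with averaged probability $C/A$. Consequently
$$\langle\mathbf 1\{b\ge A\}\mathbf 1_{\mathcal D_V}\rangle\le C/A.\tag{4.11}$$

Suppose the two maximizers use a common point in $J_0$ and one in $J_j$. By coalescence they agree on $[0,2]$. At the time of the common point in $J_j$ they differ by $\delta e_i$. Hence
$$|Y_i^j\circ\tau-Y_i^j-\delta|\le O_i+O_i\circ\tau,$$
and therefore
$$[Y_i^j\circ\tau]_M-[Y_i^j]_M\ge\delta\,\mathbf 1\{|Y^j_i|\le M-1\}-O_i-\min(3M,O_i)\circ\tau .$$
By (4.7), $\langle\min(3M,O_i)\circ\tau\rangle\le2\langle O_i\rangle+CM\delta^2$. Multiply the last display by $c_j$, sum over $j$, and use (4.3), (4.10) and (4.11). This gives
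$$\langle F_i\circ\tau-F_i\rangle\ge\delta Q[c]-C\delta/M-CM\delta^2-CN^{-1/3}-C_NM/A.$$

Comparing with (4.8) and (4.6), we obtain
$$Q[c]\le\frac CM+CM\delta+\frac{C}{\delta N^{1/3}}+\frac{C_NM}{\delta A}+CM\sqrt{N(e^{-A}+e^{-\nu})}.$$
Choose $M$ large, then $\delta$ small, then $N$ large, then $A$ large. Choose $\eta$ as required in Step 3. For all large $d$ the right side is at most $\varepsilon$. Take $C_\varepsilon=2AN$. ∎

## 5. Proofs of the fluctuation results

Apply Proposition 4.1 with $\varepsilon=e^{-16}$, and put
$$C_1=C_\varepsilon+16,\quad\theta=1/C_1,\quad m=\eta d/2,\quad n=\lfloor\theta m/8\rfloor,\quad\Lambda=(4/3)^{n/2}.$$
Thus $m$ and $\log\Lambda$ are both of order $d$. From now on $d$ exceeds a large universal constant.

The induction concerns the following statement.

**$\mathcal P(\ell,\lambda,H)$:** *whenever $|W|\le\ell$, $\Lambda W\subset I\subset[0,T]$ and $I$ is $H$-tame, we have a.s.*
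$$\mathbb Q_\lambda\big[e^{\phi_W(2\lambda)/2}\mid\mathcal G_I\big]\le e^{m/16}.\tag{5.1}$$

By Lemma 3.4(d), the bound (5.1) implies
$$\mathbb Q_\lambda[e^{u(W)/4}\mid\mathcal G_I]\le2e^{m/16}.\tag{5.2}$$

### 5.1. Following an excess to smaller scales

Fix $\lambda$ and $I$, and condition on $\mathcal G_I$. For $W\subset I$, set
$$u^*(W)=\min(u(W),m),\qquad Z(W)=\mathbb Q[e^{\theta u^*(W)}\mid\mathcal G_I]\in[1,e^{\theta m}].$$
Let $\widehat W=\frac43W$. In coordinates where $\widehat W=[0,16]$, we have $W=[2,14]$. Define $W_-=[0,9]$ and $W_+=[7,16]$. Both have length $\frac34|W|$.

**Lemma 5.1.** *If $\widehat W\subset I$, then $Z(\widehat W)>e^4Z(W)$ or $\max_\pm Z(W_\pm)\ge e^{-2}Z(W)$.*

*Proof.* Consider the event $\mathcal A=\{\max_\pm u^*(W_\pm)\ge u^*(W)-C_1\}$. Condition on $z$ and $\mathcal G_{\widehat W}$, and suppose that $\mathbb E_{\widehat W}e^X\le e^{2m}$. Then $\mathcal A$ fails with probability at most $3\varepsilon$, as the following two cases show.

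- If $u(\widehat W)>2m$, Lemma 3.4(b) gives $u(W_-)+u(W_+)\ge2m-16$ except with probability $\varepsilon$.
- If $u(\widehat W)\le2m$, Proposition 4.1 gives $\min(\alpha,\beta)<C_\varepsilon$ except with probability $\varepsilon$. By Lemma 3.4(a), both $u[2,16]$ and $u[0,14]$ are at least $u(W)-16$ except with probability $2\varepsilon$.

We have $u^*(W)\le u^*(\widehat W)+(u(W)-u(\widehat W))_+$. By Lemma 3.4(a), the exponential of the last term has conditional mean at most $2$. Apply Cauchy–Schwarz, and use Lemma 3.4(c) for the event $\{\mathbb E_{\widehat W}e^X>e^{2m}\}$. This gives
$$\mathbb Q[e^{\theta u^*(W)};\mathcal A^c\mid\mathcal G_I]\le\sqrt{6\varepsilon}\,Z(\widehat W)+e^{-m}\le3e^{-8}Z(\widehat W).$$
Hence $Z(W_-)+Z(W_+)\ge e^{-1}\big(Z(W)-3e^{-8}Z(\widehat W)\big)$, and the lemma follows. ∎

**Lemma 5.2.** *Assume $\mathcal P(\ell,\lambda,H)$. Let $I$ be $H$-tame with $|I|\le\Lambda^2\ell$. If $R\ge200$ and $RW\subset I$, then*
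$$\mathbb Q(u(W)\ge m\log R\mid\mathcal G_I)\le R^{-2}.$$

*Proof.* If $R\ge\Lambda^2$, then (5.2) applies to $W$, and Markov's inequality suffices.

Let $R<\Lambda^2$ and suppose the conclusion fails. Then $\log Z(W)\ge\theta m-2\log R$. Starting from $W_0=W$, define intervals recursively. If the first alternative of Lemma 5.1 holds for $W_j$, take $W_{j+1}=\widehat{W_j}$. Otherwise take the shorter interval given by the second alternative.

Write $|W_j|=(3/4)^{k_j}|W|$. Each move increases $\log Z(W_j)+3k_j$ by at least $1$. Thus
$$\theta m\ge\log Z(W_j)\ge\theta m-2\log R+j-3k_j.\tag{5.3}$$
It follows that $k_j\ge(j-2\log R)/3$, and so $|W_j|\le R^{1/5}(3/4)^{j/3}|W|$.

Summing these lengths shows that every $\widehat{W_j}$ stays within $12R^{1/5}|W|$ of the centre of $W$. So it stays inside $\frac R2W$, and the construction can continue indefinitely.

Since $k_j\to\infty$, some $k_j$ equals $n$. As $2\log R\le n$, (5.3) then gives
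$$\log Z(W_j)\ge\theta m-4n\ge\theta m/2.$$
On the other hand, $|W_j|\le\ell$ and $\Lambda W_j\subset I$. By (5.2) and Jensen's inequality, $Z(W_j)\le2e^{\theta m/4}$. This is a contradiction. ∎

**Lemma 5.3.** *There is a universal $C_2$ with the following property. Assume $\mathcal P(\ell,\lambda,H)$, and let $I$ be $H$-tame with $|I|\le\Lambda^2\ell$. If $I=(1+2^{-i})J$ for an integer $i\ge1$, then*
$$\mathbb Q\big(\max(u(J),\phi_J(\lambda))\ge y_i\mid\mathcal G_I\big)\le\tfrac1{10},\qquad y_i:=C_2m\,i^3 .$$

*Proof.* Take $R=200i$. Split $J$ according to the dyadic scale of the distance to $I^c$, and cut each resulting interval into $R$ equal parts. This gives $k\le4Ri$ intervals $W$ with $RW\subset I$.

By Lemma 5.2, all of them have $u(W)\le m\log R$, except with probability $k/R^2\le1/50$. Apply Lemma 3.4(b) to add them one at a time. Except with a further probability $1/100$,
$$u(J)\le km\log R+k\log(100k).$$
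Finally, Lemma 3.4(e) gives $\phi_J(\lambda)\le2u(J)+20$ except with probability $2e^{-5}$. ∎

### 5.2. The induction step

Lemma 5.3 reaches much longer intervals than $\mathcal P$ does, but it only gives a bound with constant probability. We recover (5.1) by lowering the tilt by a constant factor.

**Proposition 5.4.** *There is a universal $K$ such that $\mathcal P(\ell,\lambda,2H)$ implies $\mathcal P(\Lambda\ell,\lambda/K,H)$.*

*Proof.* Choose a universal integer $i_0$ such that
$$\sum_{i\ge i_0}\lceil2y_{i+1}\rceil2^{-i}\le\log\Lambda .\tag{5.4}$$
This is possible because $m/\log\Lambda$ is bounded. Put $K=\max(3,32C_2i_0^3)$.

Let $|W|\le\Lambda\ell$ and $\Lambda W\subset I$, where $I$ is $H$-tame. For $J\subset I$, define
$$A_J=\mathbb E_Je^{\lambda L},\qquad\mathcal N(J)=\frac{\mathbb E_I[A_J^{1/K}]}{\mathbb E_Ie^{\lambda L/K}}=\mathbb Q_{\lambda/K}\big[e^{\phi_J(\lambda)/K-\phi_J(\lambda/K)}\mid\mathcal G_I\big].$$
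By Jensen's inequality and (3.2), $\mathcal N(J)\le e^H$.

Let $J'=(1+2^{-i})J\subset\Lambda W$. We claim that
$$\mathcal N(J)\le2e^{y_i/K}+2^{-1/K}\mathcal N(J').\tag{5.5}$$
Put $\mathcal B=\{\phi_J(\lambda)\ge y_i\}\in\mathcal G_J$. Its complement contributes at most $e^{y_i/K}$ to $\mathcal N(J)$. On $\mathcal B$, Jensen's inequality gives
$$\mathbb E_{J'}[A_J^{1/K};\mathcal B]\le\big(\mathbb E_{J'}[A_J;\mathcal B]\big)^{1/K}=A_{J'}^{1/K}\,\mathbb Q_\lambda(\mathcal B\mid\mathcal G_{J'})^{1/K}.$$
Since $|J'|\le\Lambda^2\ell$, Lemma 5.3 bounds the last probability by $1/2$ when $J'$ is $2H$-tame.

For the remaining case, put $V=\mathbb E_{J'}e^{L^*/2}$. Then $A_{J'}^{1/K}\le V^{1/2}$, and
$$\mathbb E_I[V^{1/2};V>e^{2H}]\le e^{-H}\mathbb E_IV\le1.$$
This proves (5.5).

Apply (5.5) successively to $\lceil2y_{i+1}\rceil$ concentric steps, each of ratio $1+2^{-i}$. Since $1-2^{-1/K}\ge1/(2K)$, we get
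$$\mathcal N(\text{innermost})\le4Ke^{y_i/K}+4^{-y_{i+1}/K}\,\mathcal N(\text{outermost}).$$
For large $d$, a bound $5Ke^{y_{i+1}/K}$ on the outermost interval therefore gives the bound $5Ke^{y_i/K}$ on the innermost one.

Begin with $i$ so large that $y_{i+1}\ge KH$, and decrease $i$ to $i_0$, arranging that the last interval is $W$. By (5.4), all the intervals fit inside $\Lambda W$, however large $H$ is. We conclude that
$$\mathcal N(W)\le5Ke^{y_{i_0}/K}\le e^{m/16}.$$

Finally, Lemma 3.3 gives
$$\frac{\phi_W(\lambda)}K-\phi_W(\lambda/K)\ge\frac{K-1}4\,\phi_W(2\lambda/K)\ge\frac12\phi_W(2\lambda/K).$$
So (5.1) holds at the tilt $\lambda/K$. ∎

### 5.3. Short intervals

**Lemma 5.5.** *There is $c_d>0$ such that, for $H\ge1$ and $\lambda\le c_d/\log(TH)$, the bound (5.1) holds for every $H$-tame $I$ and every $W\subset I$ with $|W|\le1$.*

*Proof.* Let $D\ge0$ be the decrease in $L$ when $\omega_W$ is deleted. Then $\phi_W(2\lambda)\le8\lambda\log\mathbb E_We^{D/4}$ for $\lambda\le1/8$.

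Suppose $\max|\gamma|\le r$. Replace $\gamma$ by a segment between its first and last collected points in $W$. This shows that $D\le D_r$. Here $D_r$ is the maximum, over chains of points in $W\times\{|x|\le r\}$, of the total weight minus the entropy in excess of that of the chord.

Sum over the first and last points of the chain, and apply (3.1) and shear invariance to the points between them. This gives
$$\mathbb Ee^{D_r/2}\le C_d(1+r)^{2d}.$$

Put $H_W=\log\mathbb E_We^{L^*/2}$ and take $r^2=16TH_W$. By (3.2), $\max|\gamma|>r$ forces $L^*>4H_W$. Also $D\le L^*$, and $\mathbb E_W[e^{L^*/4};L^*>4H_W]\le1$. Hence
$$\mathbb E_We^{D/4}\le C_d\big(T(1+H_W)\big)^d .$$

By Cauchy–Schwarz, $\mathbb Q[e^{H_W/2}\mid\mathcal G_I]\le e^H$, so $\mathbb Q[H_W\mid\mathcal G_I]\le2H$. If $4\lambda d\le1$, Jensen's inequality bounds the left side of (5.1) by $\big(C_dT^d(1+2H)^d\big)^{4\lambda}$. For small $c_d$ this is at most $e$. ∎

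### 5.4. Proof of Theorem 2.1

*Concentration.* By (3.2), the interval $[0,T]$ is $H$-tame for $H=C_dT^{1+d/2}$. Put $k=\lceil\log T/\log\Lambda\rceil$. Lemma 5.5 gives $\mathcal P(1,\lambda_0,2^kH)$ with $\lambda_0=c_d/\log T$, after decreasing $c_d$. Applying Proposition 5.4 $k$ times gives $\mathcal P(T,\lambda,H)$ with
$$\lambda=K^{-k}\lambda_0\ge c_d'\,T^{-C/d}/\log T .$$

Apply Lemma 5.3 to $I=[0,T]$ with $i=\lceil\log_2T\rceil$. The two components of $I\setminus J$ have length at most $1$, so they satisfy (5.2) by Lemma 5.5. By Lemma 3.4(b), we have $u(I)\le Cm\,i^3$ with $\mathbb Q$-probability at least $1/2$.

Since $\phi_I$ is deterministic, Lemma 3.4(e) gives $\phi_I(\lambda)\le Cm\,i^3$. Lemma 3.3 now yields
$$\mathbb Ee^{\pm(L_T-\mathbb EL_T)/\sigma_T}\le e,\qquad\sigma_T=C_dT^{C/d}(\log T)^4.\tag{5.6}$$
Choose $C_0$ larger than the constant $C$ in (5.6), and choose $d_0>3C_0$.

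*The mean.* We use a doubling argument, as in [14]. The function $f(T)=\mathbb EL_T$ is positive and superadditive.

For $y\in\mathbb Z^d$, let $L_y'$ be the passage value from $(0,0)$ to $(T+1,y)$, and let $L_y''$ be that from $(T-1,y)$ to $(2T,0)$. Rounding the midpoint of the maximizer gives
$$L_{2T}\le d+\max_y(L_y'+L_y'').$$
By shear invariance, each of $L_y'$ and $L_y''$ has the law of $L_{T+1}-|y|^2/(2T+2)$. Bound the exponential of the maximum by a sum, and use Cauchy–Schwarz and (5.6). This gives
$$f(2T)\le2f(T+1)+C_d\sigma_{T+1}\log T .$$

Thus $\tilde f(s)=f(s+2)$ satisfies $\tilde f(2s)\le2\tilde f(s)+C_ds^\kappa$ for $s\ge1$. Since $\kappa<1$, summing over dyadic scales shows that $\mu=\lim f(T)/T$ is finite, and that
$$0\le\mu T-f(T)\le C_dT^\kappa.$$
With (5.6), this proves the first assertion after enlarging $C_d$.

*The maximizer.* Put $\lambda=1/\sigma_T$. Cauchy–Schwarz, Lemma 3.1 and (5.6) give
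$$\mathbb Ee^{\frac\lambda2\int h\cdot d\gamma}\le e^{1+\lambda\|h\|^2/4}.$$
Take $h$ proportional to $(\mathbf 1_{[s,s']}-(s'-s)/T)e_i$. Since $\gamma(0)=\gamma(T)$, each coordinate of $\gamma(s')-\gamma(s)$ has Gaussian tails on the scale $\sqrt{\sigma_T(s'-s)}$. Dyadic chaining gives $\mathbb E\max|\gamma|^2\le Cd\,\sigma_TT$.

For $1\le T\le2$, both assertions follow from (3.2). ∎

### 5.5. Proof of Theorem 2.2

In this proof, constants may depend on $d$ and $B$. Let $L^b_t=\sup\{\Omega-b\,\mathrm{Ent}\}$, over paths from $(0,0)$ to $(t,0)$. The map $(s,x)\mapsto(b^{-q}s,b^{q/d}x)$ preserves volume and multiplies $\mathrm{Ent}$ by $b$. Hence $L_t^b$ has the law of $L_{b^{-q}t}$.

Put $D=T^{2\kappa}$. By Theorem 2.1, for $D\le t\le T$ and $b$ in a compact subset of $(0,\infty)$,
$$|L^b_t-\mu b^{-q}t|\le D\tag{5.7}$$
except with probability $Ce^{-cT^\kappa}$.

*Upper bound.* The minimum defining $\mathtt c(B)$ is attained at $b=\mathtt c'(B)$. For this $b$, we have $\mathcal L_B(T)\le L_T^b+bBT\le\mathtt c(B)T+D$.

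*Lower bound.* We concatenate paths from $0$ to $0$ on consecutive blocks of lengths $t_k=2^{-k}T$. We stop before $t_k$ falls below $AD$, where $A$ is a large constant, and stay at $0$ afterwards.

Before block $k$, the remaining time is $2t_k$. Write the remaining entropy budget as $2t_kB_k$, so that $B_1=B$. On block $k$, use the maximizer $\gamma_k$ for $b_k=\mathtt c'(B_k)$. This parameter depends only on earlier blocks.

Suppose that $B_k\in[B/2,2B]$, and that (5.7) holds on this block at $b_k$ and at $b_k\pm\sqrt{D/t_k}$. Convexity in $b$ then gives
$$|\mathrm{Ent}(\gamma_k)-B_kt_k|\le C\sqrt{Dt_k}.$$
Since $\mathrm{Ent}(\gamma_k)+t_kB_{k+1}=2t_kB_k$, we get $|B_{k+1}-B_k|\le C\sqrt{D/t_k}$. For large $A$, these increments keep every $B_k$ in $[B/2,2B]$. In particular the constraint is respected.

By (5.7) and Taylor's formula for $\mathtt c$,
$$\Omega(\gamma_k)\ge\mu b_k^{-q}t_k+b_k\mathrm{Ent}(\gamma_k)-D\ge2t_k\,\mathtt c(B_k)-t_k\,\mathtt c(B_{k+1})-CD .$$
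The sum over $k$ telescopes, and gives $\mathcal L_B(T)\ge\mathtt c(B)T-CD\log T$. Only $O(\log T)$ events of the form (5.7) were used, so a union bound completes the proof. ∎
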